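\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{enumerate}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{es}[thm]{Example}
\newtheorem{introthm}{Theorem}
\newtheorem{quest}[introthm]{Question}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\rk}{rk}

\title{Cayley lengths of lattice polytopes}
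\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a logarithmic factor, the least Cayley length $\lambda(d,s)$ of a lattice polytope of dimension $d$ and degree at most $s$. For $d+1=(4-\delta)s$ with $s^{-1/3}\le\delta<2$ it lies between constant multiples of $\delta^{-2}$ and $\delta^{-2}\log(4/\delta)$, and for $d+1\ge 4s$ it equals $d+1-4s+s^{2/3+o(1)}$. We also show that $\lambda(d,s)=2$ when $s$ is large and $2s<d\le 2.06\,s$.
\end{abstract}

\maketitle

\section{Introduction}

A lattice polytope $P$ of dimension $d$ is a Cayley polytope of length $k$ if it has a lattice projection onto a unimodular simplex with $k$ vertices. The largest such $k$ is the \textit{Cayley length} $\ell(P)$. This invariant describes the linear spaces in the associated polarized toric variety, which is covered by $(k-1)$-planes exactly when $k\le \ell(P)$ \cite{Ito}. Cayley structures also index the components of Fano schemes of toric varieties \cite{IZ}.

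Batyrev and Nill \cite{BN} asked if $\ell(P)$ must be large when $d$ is large compared with the degree $s$ of the $h^*$-polynomial of $P$. Haase, Nill and Payne \cite{HNP} confirmed this by proving that $\ell(P)\ge d+1-(s^2+19s-4)/2$. For smooth polytopes one has
\begin{equation}\label{strong}
\ell(P)\ge d+1-2s
\end{equation}
by \cite{DDP,DN}, and Dickenstein and Nill conjectured that (\ref{strong}) always holds. Its first consequence, that $\ell(P)\ge 2$ when $d>2s$, was proved recently in \cite{Weak}. However (\ref{strong}) itself is false. Higashitani \cite{Hig} found counterexamples among the simplices associated to binary codes, and proposed to replace $2$ by a larger constant.

This leaves open what the correct statement is. We denote by $\lambda(d,s)$ the least Cayley length of a lattice polytope of dimension $d$ and degree at most $s$.

\begin{quest}\label{question}
How does $\lambda(d,s)$ grow when $d\ge 2s$?
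\end{quest}

In this paper we answer Question \ref{question} for all such $d$ and $s$, up to a logarithmic factor. The answer is not a linear function. As long as $d/s$ stays below $4$ and away from it, $\lambda(d,s)$ is bounded. It grows like the inverse square of the distance from $d/s$ to $4$, and it becomes linear in $d$ only after a window of width about $s^{2/3}$.

\begin{introthm}\label{main}
There are absolute constants $c_1,c_2>0$ with the following property. Let $s\ge 2$ and $d\ge 2s$, and define $\delta$ by $d+1=(4-\delta)s$.
\begin{enumerate}
\item If $\delta\ge s^{-1/3}$ then
$$c_1\,\delta^{-2}\le \lambda(d,s)\le c_2\,\delta^{-2}\log(4/\delta).$$
\item If $\delta\le s^{-1/3}$ then
$$c_1\,s^{2/3}\le \lambda(d,s)-\max\{0,d+1-4s\}\le c_2\,s^{2/3}(\log s)^{1/3}.$$
\item If $s$ is sufficiently large and $2s<d\le 2.06\,s$ then $\lambda(d,s)=2$.
\end{enumerate}
\end{introthm}

In particular the best function that can replace $(s^2+19s-4)/2$ in the theorem of Haase, Nill and Payne is $4s-s^{2/3+o(1)}$. We do not know if the logarithms in Theorem \ref{main} are necessary.

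The upper bounds come from random binary codes. For the lower bounds we associate to an arbitrary lattice polytope a sequence of characters of a finite group. Its subsequences of sum zero give Cayley structures, and its values bound the degree from below. For simplices this is the usual description by a finite abelian group \cite{BH}, and Nill \cite{Nill} proved that a simplex with $d\ge 4s-1$ is a lattice pyramid. To pass to all polytopes we use the iterated circuits of Esterov \cite{Est}. The exponents $2$ and $2/3$ then come from a variant of Tiet\"av\"ainen's bound on the covering radius of a code \cite{Tie}.

The paper is organised as follows. In Section \ref{defs} we fix notation and state the inequality behind the lower bounds (Theorem \ref{inequality}). In Section \ref{codes} we construct simplices of small Cayley length (Theorem \ref{examples}). Section \ref{circuits} treats arbitrary polytopes and defines their characters. We prove Theorem \ref{inequality} and deduce Theorem \ref{main} in Section \ref{proofs}.

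\section{Definition of $\lambda(d,s)$}\label{defs}

In this section we define the degree and the Cayley length and state the inequality that relates them. Logarithms are natural unless a base is indicated.

Let $M$ be a lattice of rank $n=d+1$ and let $h$ be a primitive element of the dual lattice $M^*$. A \textit{lattice polytope} of dimension $d$ is a polytope $P$ whose set of vertices $\A$ is contained in $M\cap\{h=1\}$ and spans $M_\RR=M\otimes\RR$. Its \textit{degree} $s(P)$ is the degree of its $h^*$-polynomial. We use three standard facts (see \cite{BN,BR}).
\begin{itemize}
\item[(I)] The least value of $h$ at a point of $M$ in the interior of the cone $\pos(\A)$ is $n-s(P)$.
\item[(II)] If $P$ is a simplex then $s(P)$ is the largest value of $h$ at a point of $M$ of the form $\sum_{a\in\A}\mu_a a$ with $0\le\mu_a<1$.
\item[(III)] The lattice pyramid over $P$ has the same degree as $P$.
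\end{itemize}

\begin{deff}
A \textit{Cayley structure} of length $k$ on $P$ is a partition of $\A$ into $k$ nonempty parts such that the indicator function of each part is the restriction to $\A$ of an element of $M^*$. The \textit{Cayley length} $\ell(P)$ is the largest length of a Cayley structure. We put $q(P)=n-\ell(P)$ and
$$\lambda(d,s)=\min\{\ell(P):\dim P=d,\ s(P)\le s\}.$$
\end{deff}

The $k$ elements of $M^*$ in the definition are the coordinates of a projection of $P$ onto a unimodular simplex. Hence $1\le \ell(P)\le n$, and $q(P)$ is the least $q$ such that $P$ is a Cayley sum of lattice polytopes in $\RR^q$. Merging parts gives a Cayley structure of every length between $1$ and $\ell(P)$.

In Section \ref{proofs} we establish the following two results.

\begin{thm}\label{inequality}
Let $P$ be a lattice polytope and put $s=s(P)$, $\ell=\ell(P)$ and $q=q(P)$. Then
$$4s\ge q+\frac{1}{140}\max\Big\{\frac{q}{\sqrt{\ell}},\ q^{2/3}\Big\}.$$
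\end{thm}

\begin{cor}\label{optimal}
Let $f(s)$ be the largest value of $q(P)$ over all lattice polytopes of degree at most $s$. There is an absolute constant $c_2$ such that for $s\ge 2$
$$4s-c_2\,s^{2/3}(\log s)^{1/3}\le f(s)\le 4s-\frac{s^{2/3}}{140}.$$
\end{cor}

\begin{remark}\label{pyramid}
A Cayley structure of length $k$ on the lattice pyramid over $P$ restricts to one of length at least $k-1$ on $P$. By (III) we get $\lambda(d+1,s)\le\lambda(d,s)+1$.
\end{remark}

\section{Simplices and binary codes}\label{codes}

In this section we construct the simplices that give the upper bounds in Theorem \ref{main}.

\begin{thm}\label{examples}
\leavevmode
\begin{enumerate}
\item For all integers $2\le L\le n$ there is a lattice simplex $P$ of dimension $n-1$ with $\ell(P)<L$ and
$$4s(P)\le n\Big(1+5\sqrt{\frac{\log L}{L}}\Big).$$
\item For all sufficiently large $n$ there is a lattice simplex $P$ of dimension $n-1$ with $\ell(P)\le 2$ and $s(P)\le 0.485\,n$.
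\end{enumerate}
\end{thm}

We use the correspondence between codes and simplices from \cite{BH,Hig}. The \textit{weight} of a vector in $\FF_2^n$ is the number of its nonzero coordinates. Let $E$ be the subspace of vectors of even weight. For a subspace $K\subseteq E$ consider the lattice
$$M_K=\{x\in\tfrac12\ZZ^n: 2x \bmod 2\in K\}.$$
The form $h=x_1+\dots+x_n$ is integral on $M_K$. Thus the standard basis vectors are the vertices of a lattice simplex $P_K$ of dimension $n-1$.

\begin{lemma}\label{dictionary}
The largest weight of a vector in $K$ is $2s(P_K)$. The Cayley structures on $P_K$ are the partitions of $\{1,\ldots,n\}$ into supports of nonzero vectors of the orthogonal space $K^\perp$.
\end{lemma}

\begin{proof}
The points of $M_K\cap[0,1)^n$ are the vectors $v/2$ with $v\in\{0,1\}^n$ representing an element of $K$, so the first claim follows from (II). The only linear form that restricts to the indicator function of a set $I$ of vertices is $\sum_{i\in I}x_i$. It is integral on $M_K$ if and only if $\sum_{i\in I}v_i=0$ in $\FF_2$ for all $v\in K$.
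\end{proof}

\begin{es}
Let $K\subseteq\FF_2^7$ be the dual of the Hamming code. Its nonzero vectors have weight $4$ and those of $K^\perp$ have weight at least $3$. Then $d=6$, $s(P_K)=2$ and $\ell(P_K)\le 2$, while (\ref{strong}) predicts length at least $3$. This is one of the simplices studied in \cite{Hig}.
\end{es}

The proof of Theorem \ref{examples} is Varshamov's argument with random linear codes \cite{Var}, applied to partitions instead of single vectors.

\begin{proof}[Proof of Theorem \ref{examples}]
Fix an integer $r\ge1$ and a real number $w\ge 0$. Let $K$ be the span of $r$ independent and uniformly distributed elements of $E$.

Consider a partition of $\{1,\ldots,n\}$ into nonempty sets $I_1,\ldots,I_L$. The only vectors orthogonal to $E$ are $0$ and $(1,\ldots,1)$. Hence the forms $\sum_{i\in I_j}v_i$ with $1\le j\le L-1$ are linearly independent on $E$, and they all vanish on $K$ with probability $2^{-r(L-1)}$. There are at most $L^n$ partitions, so by Lemma \ref{dictionary}
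$$\Pr\big(\ell(P_K)\ge L\big)\le L^n2^{-r(L-1)}.$$

Each of the $2^r-1$ nontrivial combinations of the generators is uniformly distributed in $E$, and $E$ has index $2$ in $\FF_2^n$. If $W$ is the weight of a uniformly distributed element of $\FF_2^n$ we get
$$\Pr\big(2s(P_K)>w\big)\le 2^{r+1}\Pr(W>w).$$
Therefore there is a simplex with $\ell(P)<L$ and $2s(P)\le w$ as soon as
\begin{equation}\label{union}
L^n2^{-r(L-1)}+2^{r+1}\Pr(W>w)<1.
\end{equation}

For (1) we choose
$$r=\Big\lceil\frac{n\log_2L}{L-1}\Big\rceil+2,\qquad a=\sqrt{\frac{n(r+2)\log 2}{2}},\qquad w=\frac n2+a.$$
The first term of (\ref{union}) is at most $1/4$. Hoeffding's inequality $\Pr(W>w)\le e^{-2a^2/n}$ shows that the second is at most $1/2$. Since $2\le L\le n$ we have $n\log L/(L-1)\ge\log 2$, and so
$$(r+2)\log 2\le\frac{n\log L}{L-1}+5\log 2\le\frac{12\,n\log L}{L}.$$
We conclude that $4s(P)\le n+2a\le n+n\sqrt{24\log L/L}$.

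For (2) we choose $L=3$, $r=\lceil 0.8\,n\rceil$ and $w=0.97\,n$. The first term of (\ref{union}) tends to zero because $2^{1.6}>3$. We have $\Pr(W>w)\le 2^{(H(0.03)-1)n}$, where $H$ is the binary entropy function, and $H(0.03)<0.195$. Thus the second term is at most $4\cdot 2^{-0.005n}$, and (\ref{union}) holds for large $n$.
\end{proof}

\section{Iterated circuits}\label{circuits}

In this section we find a substitute for Lemma \ref{dictionary} that applies to every lattice polytope. We write characters additively, as homomorphisms to $\RR/\ZZ$.

\begin{thm}\label{characters}
Let $P$ be a lattice polytope of dimension $n-1$. There are a finite abelian group $G$, characters $\chi_1,\ldots,\chi_m$ of $G$ with $1\le m\le n$ and $\chi_1+\dots+\chi_m=0$, and elements $\varepsilon_1,\ldots,\varepsilon_m\in\{0,\frac12\}\subseteq\RR/\ZZ$ such that the following hold.
\begin{itemize}
\item[(i)] If there are $k$ pairwise disjoint nonempty sets $I\subseteq\{1,\ldots,m\}$ with $\sum_{i\in I}\chi_i=0$ then $\ell(P)\ge k$.
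\item[(ii)] For every $x\in G$ we have $2s(P)\ge n-N(x)$, where $N(x)$ is the number of indices $i$ with $\chi_i(x)=\varepsilon_i$.
\end{itemize}
\end{thm}

We prove this by splitting the vertices into blocks, each of which produces interior points of small height. A block is built by adding one circuit at a time, as in \cite{Est}.

By a \textit{configuration} we mean a finite nonempty family $\B$ of rational vectors in a real vector space, together with a linear form $h$ that equals $1$ on $\B$. Repeated vectors are allowed. We write $\rk\B$ for the dimension of $\lin\B$, and $\ZZ_0\B$ for the group generated by the differences of elements of $\B$. A \textit{positive combination} of $\B$ is a linear combination in which every coefficient is strictly positive.

\begin{deff}
A configuration $\B$ is \textit{full} if every $x\in\lin\B$ with $h(x)>(\rk\B-1)/2$ is congruent modulo $\ZZ_0\B$ to a positive combination of $\B$.
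\end{deff}

A single vector is full. In general the condition says that the covering radius of $\conv(\B)$ with respect to $\ZZ_0\B$ is at most half of its dimension. This is the bound that was proposed in \cite{CSS} for polytopes with an interior lattice point.

\begin{lemma}\label{extend}
Let $\B\sqcup\C$ be a configuration such that $\B$ is full and $\rk(\B\sqcup\C)=\rk\B+|\C|-1$. Suppose that there are nonzero integers $b_c$, for $c\in\C$, with $\sum_c b_c\,c\in\lin\B$ and $\sum_c b_c\neq0$. Then $\B\sqcup\C$ is full.
\end{lemma}

\begin{proof}
Let $x\in\lin(\B\sqcup\C)$ satisfy
$$h(x)>\frac{\rk\B-1}{2}+\frac{|\C|-1}{2},$$
and choose real numbers $\alpha_c$ with $x-\sum_c\alpha_c\,c\in\lin\B$. For $\theta\in[0,1]$ let $\mu_c(\theta)$ be the number in $(0,1]$ that is congruent to $\alpha_c+\theta b_c$ modulo $\ZZ$. Put $F(\theta)=\sum_c\mu_c(\theta)$ and let $F_0$ be the infimum of $F$.

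Each $b_c$ is a nonzero integer, so the mean of $F$ on $[0,1]$ is $|\C|/2$. Modulo $\ZZ$ the function $F$ is affine with nonzero integer slope $\sum_cb_c$. Hence the fractional part of $F-F_0$ has mean $1/2$. A nonnegative number is at least its fractional part, and so $|\C|/2-F_0\ge1/2$. It follows that we can fix $\theta$ with $h(x)-F(\theta)>(\rk\B-1)/2$.

Choose $o\in\B$, consider the integers $j_c=\alpha_c+\theta b_c-\mu_c(\theta)$, and put
$$y=x-\sum_c\mu_c(\theta)\,c-\sum_cj_c\,(c-o).$$
Modulo $\lin\B$ this vector equals $-\theta\sum_cb_c\,c$, hence $y\in\lin\B$. Moreover $h(y)=h(x)-F(\theta)$. Since $\B$ is full, $y$ is congruent modulo $\ZZ_0\B$ to a positive combination $y'$ of $\B$. Then $y'+\sum_c\mu_c(\theta)\,c$ is a positive combination of $\B\sqcup\C$ which is congruent to $x$ modulo $\ZZ_0(\B\sqcup\C)$.
\end{proof}

\begin{lemma}\label{maximal}
Let $\B$ be a maximal full subfamily of a configuration $\A$. Then there is a linear form that equals $1$ on $\B$ and $0$ on $\A\setminus\B$.
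\end{lemma}

\begin{proof}
Suppose that there is no such form. Then there is an integer relation $\sum_{a\in\A}b_a\,a=0$ with $\sum_{a\in\B}b_a\ne0$. Applying $h$ we see that $\sum_{a\notin\B}b_a\neq0$. Thus there is a rational relation among the vectors of $\A\setminus\B$ modulo $\lin\B$ whose coefficients have nonzero sum. Choose one with minimal support $\C$, and scale it to have integer coefficients.

If the space of relations among the vectors of $\C$ modulo $\lin\B$ had dimension at least $2$, it would contain a nonzero rational relation with coefficient sum zero. Subtracting a suitable multiple of it would shrink $\C$ without changing the sum. Hence this space has dimension $1$, that is $\rk(\B\sqcup\C)=\rk\B+|\C|-1$. By Lemma \ref{extend} the family $\B\sqcup\C$ is full, which contradicts the maximality of $\B$.
\end{proof}

\begin{prop}\label{blocks}
Let $\A$ be a configuration of rank $n$. There are a partition $\A=\A_1\sqcup\dots\sqcup\A_m$ into nonempty parts, positive integers $n_1,\ldots,n_m$ with sum $n$, and linear forms $u_1,\ldots,u_m$ such that
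\begin{itemize}
\item[(i)] $u_i$ equals $1$ on $\A_i$ and $0$ on $\A\setminus\A_i$;
\item[(ii)] every $x\in\lin\A$ is congruent modulo $\ZZ\A$ to a positive combination $x'$ of $\A$ with
$$\frac{n_i-1}{2}<u_i(x')\le\frac{n_i+1}{2}\qquad\text{for all }i.$$
\end{itemize}
\end{prop}

\begin{proof}
We argue by induction on $n$. Let $\A_1$ be a maximal full subfamily, let $n_1$ be its rank and let $u_1$ be the form given by Lemma \ref{maximal}. On $\lin\A_1$ we have $u_1=h$. Given a vector in $\lin\A_1$, we can add an integer multiple of an element of $\A_1$ to bring the value of $u_1$ into the interval $(\frac{n_1-1}2,\frac{n_1+1}2]$. As $\A_1$ is full, the vector is then congruent modulo $\ZZ\A_1$ to a positive combination of $\A_1$ on which $u_1$ lies in this interval. This proves the statement if $\A_1=\A$.

Otherwise $h-u_1$ vanishes on $\A_1$ and equals $1$ on $\A\setminus\A_1$. The image of $\A\setminus\A_1$ in the quotient by $\lin\A_1$ is therefore a configuration of rank $n-n_1$. By induction we obtain $\A_i$, $n_i$ and $u_i$ for $2\le i\le m$, where we regard the $u_i$ as forms that vanish on $\lin\A_1$. This gives (i).

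Let $x\in\lin\A$. By induction there is a positive combination $y$ of $\A\setminus\A_1$ such that $x-y\in\lin\A_1+\ZZ\A$ and $u_i(y)$ lies in the required interval for $i\ge2$. By the first paragraph $x-y$ is congruent modulo $\ZZ\A$ to a positive combination $y_1$ of $\A_1$ with $u_1(y_1)$ in the required interval. Since $u_1(y)=0$ and $u_i(y_1)=0$ for $i\ge2$, the vector $x'=y+y_1$ satisfies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{characters}]
We apply Proposition \ref{blocks} to the set $\A$ of vertices of $P$. The group $G=M/\ZZ\A$ is finite. Each $u_i$ is integral on $\ZZ\A$, so it induces a character $\chi_i$ of $G$. We have $\sum_iu_i=h$, hence $\sum_i\chi_i=0$. Let $\varepsilon_i$ be the class of $(n_i+1)/2$.

If $\sum_{i\in I}\chi_i=0$ then $\sum_{i\in I}u_i$ lies in $M^*$, and it restricts to the indicator function of $\bigcup_{i\in I}\A_i$. Given $k\ge 1$ disjoint sets of this kind, the remaining characters also have sum zero. Adding their indices to one of the sets we get a Cayley structure of length $k$. This proves (i).

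Now let $x\in M$, and let $x'$ and $x''$ be the points that Proposition \ref{blocks} associates to $x$ and $-x$. Both are points of $M$ in the interior of $\pos(\A)$. The sum $u_i(x')+u_i(x'')$ is an integer in the interval $(n_i-1,n_i+1]$. It equals $n_i+1$ only if $u_i(x')=(n_i+1)/2$, and in that case $\chi_i(x)=\varepsilon_i$. Summing over $i$ and using (I) we obtain
$$2\big(n-s(P)\big)\le h(x')+h(x'')\le n+N(x),$$
which is (ii).
\end{proof}

\begin{es}
If $P$ is a simplex then every block is a single vertex and all $\varepsilon_i$ are zero. For $P=P_K$ the group $G$ is $K$ and $n-N(x)$ is the weight of $x$. By Lemma \ref{dictionary} both parts of Theorem \ref{characters} are sharp in this case.

If $P$ is the unit square then its four vertices form one block, by Lemma \ref{extend} with $\B$ a single vertex. Here $n=3$, $m=1$ and $G$ is trivial. Part (ii) gives $s(P)\ge1$, which is again an equality.
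\end{es}

\section{Proof of Theorem \ref{inequality} and Theorem \ref{main}}\label{proofs}

In this section we look for a point $x\in G$ at which $N(x)$ is small. A character of order at least $3$ takes any given value on at most a third of $G$, so the main case is that of characters of order $2$.

Tiet\"av\"ainen's bound \cite{Tie} deals with characters of order $2$ that satisfy no short relation. We need a version that allows some short relations, and we prove it with a nonnegative test function in the style of a Riesz product. We write $\EE$ for the mean over $G$.

\begin{lemma}\label{riesz}
Let $\psi_1,\ldots,\psi_b:G\to\{\pm1\}$ be nontrivial homomorphisms and let $\eta_1,\ldots,\eta_b\in\{\pm1\}$. Let $L\ge1$ be an integer with $b\ge20L$. Suppose that every family of pairwise disjoint nonempty sets $I$ with $\prod_{i\in I}\psi_i=1$ has at most $L$ members. Then there is $x\in G$ such that
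$$\sum_{i=1}^b\eta_i\psi_i(x)\le-\frac{b}{13\sqrt L}.$$
\end{lemma}

\begin{proof}
Put $\varphi_i=\eta_i\psi_i$, and denote by $\psi_J$ and $\varphi_J$ the products over a set $J$ of indices. Let $t=\lfloor b/(20L)\rfloor$. Then $t\ge 1$ and $t\ge b/(40L)$.

Choose a maximal family of pairwise disjoint nonempty sets $I$ with $|I|\le4t$ and $\psi_I=1$, and discard their elements. We discard at most $4tL$ indices, and $\psi_I\neq1$ for every nonempty set $I$ of at most $4t$ remaining indices. Among the remaining indices choose disjoint sets $B_1,\ldots,B_t$ of a common size $k$, with $k$ as large as possible, and let $B$ be their union. Fewer than $t$ indices are left over. Hence
$$b-|B|\le 4tL+t\le \frac b4\qquad\text{and}\qquad 1\le k\le \frac bt\le40L.$$

Consider the nonnegative functions
$$f_j=\frac12\Big(1-\frac1{\sqrt k}\sum_{i\in B_j}\varphi_i\Big)^2=1-\frac1{\sqrt k}\sum_{i\in B_j}\varphi_i+\frac1k\sum_{\substack{i,i'\in B_j\\ i<i'}}\varphi_i\varphi_{i'}$$
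and their product $f=f_1\cdots f_t$. Expanding it we get $f=\sum_J\gamma_J\varphi_J$, where $J$ runs over the subsets of $B$ with at most two elements in each $B_j$. The coefficients satisfy $\gamma_\emptyset=1$, $\gamma_{\{i\}}=-1/\sqrt k$, and $|\gamma_J|\le1/\sqrt k$ for all $J\ne\emptyset$.

The symmetric difference of two of these sets has at most $4t$ elements. Thus the homomorphisms $\psi_J$ are pairwise distinct, and hence orthogonal. It follows that $\EE f=1$ and that $\EE(f\varphi_i)=-1/\sqrt k$ for $i\in B$. For $i\notin B$ there is at most one $J$ with $\psi_J=\psi_i$, and this $J$ is not empty because $\psi_i$ is nontrivial. Therefore $\EE(f\varphi_i)\le1/\sqrt k$. Altogether
$$\EE\Big(f\sum_{i=1}^b\varphi_i\Big)\le\frac{-|B|+(b-|B|)}{\sqrt k}\le-\frac{b}{2\sqrt{40L}}\le-\frac b{13\sqrt L}.$$
Since $f\ge0$ and $\EE f=1$, the left hand side is a weighted average of the values of $\sum_i\varphi_i$. The lemma follows.
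\end{proof}

\begin{proof}[Proof of Theorem \ref{inequality}]
Take $G$, $\chi_i$ and $\varepsilon_i$ from Theorem \ref{characters}, and let $N_0$ be the minimum of $N$ on $G$. Let $z$, $b$ and $r$ be the numbers of indices $i$ for which $\chi_i$ has order $1$, order $2$ and order at least $3$. Put $p=n-m$ and $L=\ell-z$. Then $p\ge 0$ and
\begin{equation}\label{count}
q+L=n-z=p+b+r.
\end{equation}

Each trivial character gives a set of sum zero on its own. By part (i) of Theorem \ref{characters} we have $L\ge0$, and the indices of the nontrivial characters contain at most $L$ disjoint nonempty sets of sum zero.

If $b+r=0$ then $N_0\le z$. In this case $2s\ge n-z\ge q$ and the theorem holds. So we assume $b+r>0$. The nontrivial characters have sum zero, hence $L\ge1$.

Taking the mean of $N$ over $G$ we get
\begin{equation}\label{first}
N_0\le z+\frac b2+\frac r3.
\end{equation}
For $\chi_i$ of order $2$ put $\psi_i=(-1)^{2\chi_i}$ and $\eta_i=(-1)^{2\varepsilon_i}$. The indicator function of the condition $\chi_i(x)=\varepsilon_i$ is $(1+\eta_i\psi_i(x))/2$. Let $D=b/(13\sqrt L)$ if $b\ge20L$, and $D=0$ otherwise. There is $x\in G$ with $\sum_i\eta_i\psi_i(x)\le-D$. In the first case this is Lemma \ref{riesz}, and in the second it holds because the sum has mean zero. Hence
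\begin{equation}\label{second}
N_0\le z+\frac{b-D}2+r.
\end{equation}

We add (\ref{first}) and (\ref{second}) with weights $6/7$ and $1/7$ and obtain
$$2N_0\le2z+b+\frac{6r}7-\frac D7.$$
Part (ii) of Theorem \ref{characters} gives $4s\ge2n-2N_0$. Together with (\ref{count}) this yields
$$4s-q\ge L+p+\frac r7+\frac D7.$$
We have $L+D\ge b/(20\sqrt L)$. This is clear if $b\ge20L$, and otherwise $b/(20\sqrt L)<\sqrt L\le L$. Using (\ref{count}) again we find
$$4s-q\ge\frac{6L}7+\frac{p+b+r}{140\sqrt L}\ge\frac{6L}7+\frac q{140\sqrt L}.$$
Since $L\le\ell$, the right hand side is at least $q/(140\sqrt\ell)$. It is also at least $q^{2/3}/140$, by the first summand if $L\ge q^{2/3}$ and by the second if $L<q^{2/3}$.
\end{proof}

\begin{remark}\label{qbound}
Let $P$ have degree at most $s$, with $s\ge1$. Then $q(P)\le4s-s^{2/3}/140$. This is obvious if $q(P)\le s$, and it follows from Theorem \ref{inequality} if $q(P)>s$.
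\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Put $n=d+1$. Then $n>2s$ and $\delta<2$.

We start with the lower bounds in (1) and (2). Let $P$ have dimension $d$, degree at most $s$ and Cayley length $\ell$. If $n\ge4s$ then Remark \ref{qbound} gives $\ell\ge n-4s+s^{2/3}/140$, as required. Suppose that $n<4s$ and put $\delta_1=\max\{\delta,s^{-1/3}\}$. It is enough to show that $\ell\ge(280\,\delta_1)^{-2}$. Both $s$ and $\delta_1s$ are at least $\delta_1^{-2}$, so we may assume that $\ell\le s$ and $\ell\le\delta_1s$. Then $q=n-\ell\ge s$, and by Theorem \ref{inequality}
$$2\delta_1s\ge\delta s+\ell=4s-q\ge\frac{s}{140\sqrt\ell}.$$
This is the desired inequality.

For the upper bound in (1) put $y=4/\delta>2$ and $L=\lceil400\,y^2\log y\rceil$. The function $\log x/x$ is decreasing for $x\ge e$, and $\log y>1/2$. Hence
$$\frac{\log L}L\le\frac{\log400+3\log y}{400\,y^2\log y}\le\frac{2\log400+3}{400\,y^2}\le\frac1{25\,y^2}.$$
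If $L\le n$ then Theorem \ref{examples} gives a simplex $P$ of dimension $d$ with $\ell(P)<L$ and
$$4s(P)\le n+\frac{n\delta}4\le n+\delta s=4s.$$
If $L>n$ then every polytope of dimension $d$ has $\ell(P)<L$. In both cases $\lambda(d,s)\le 400\,y^2\log y$.

Next we prove the upper bound in (2). For $s=2$ it follows from $\lambda(d,s)\le n$ once $c_2$ is large enough. For $s\ge3$ put
$$n_0=4s-\big\lceil s^{2/3}(\log s)^{1/3}\big\rceil.$$
Then $3s\le n_0\le n$, and $n_0=(4-\delta_0)s$ with $\delta_0\ge(\log s/s)^{1/3}\ge s^{-1/3}$. Part (1) gives $\lambda(n_0-1,s)=O(s^{2/3}(\log s)^{1/3})$. By Remark \ref{pyramid} we conclude that
$$\lambda(d,s)\le\lambda(n_0-1,s)+n-n_0\le n-4s+O\big(s^{2/3}(\log s)^{1/3}\big).$$

Finally we prove (3). For large $s$ we have $0.485\,(2.06\,s+1)\le s$, so the second part of Theorem \ref{examples} gives $\lambda(d,s)\le2$. The inequality $\lambda(d,s)\ge2$ is the theorem of \cite{Weak}. To be self-contained we derive it from Theorem \ref{characters} by the classical character argument for sequences without zero sums. If $\ell(P)=1$ then no nonempty subset of $\{1,\ldots,m-1\}$ has sum zero, because its complement would have sum zero too. By orthogonality of characters the function
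$$x\mapsto\prod_{j=1}^{m-1}\Big(1-e^{2\pi\sqrt{-1}\,(\chi_j(x)-\varepsilon_j)}\Big)$$
has mean $1$. At a point $x$ where it does not vanish we have $N(x)\le1$. Hence $2s(P)\ge n-1=d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{optimal}]
The upper bound is Remark \ref{qbound}. For the lower bound we apply part (2) of Theorem \ref{main} with $d+1=4s$, and use $f(s)\ge4s-\lambda(4s-1,s)$.
\end{proof}

\end{document}
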